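\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hth}{H_{\mathrm{thick}}}
\newcommand{\Hn}{H_{\mathrm{neck}}}
\newcommand{\Htr}{H_{\mathrm{trigger}}}
\newcommand{\heat}{(\partial_t-\Delta)}

\title{Free boundary flow with surgery in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct mean curvature flow with surgery for mean-convex surfaces with free boundary in any compact Riemannian three-manifold with boundary. Previously, this was known for strictly convex barriers. In general a new operation is needed, which punctures thin layers before the surface runs into the barrier. Surgeries on necks and half necks suffice for all initial data if and only if the barrier has nonnegative mean curvature. If its mean curvature is positive, then after finitely many surgeries the flow vanishes or converges smoothly to stable minimal surfaces. The main ingredient is a noncollapsing estimate that survives surgery.
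\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mean curvature flow with surgery continues a smooth flow past its singularities by replacing thin necks with caps before they pinch. It was constructed by Huisken-Sinestrari \cite{HS} for two-convex hypersurfaces of dimension at least three, and by Brendle-Huisken \cite{BH1,BH2} and Haslhofer-Kleiner \cite{HK2} for mean-convex surfaces. Sz\'ekelyhidi \cite{Sz} recently found a variant for closed mean-convex hypersurfaces of any dimension. For surfaces with free boundary, Haslhofer \cite{H} constructed a flow with surgery in strictly convex domains, which was used in \cite{HKet} to find free boundary minimal disks. To our knowledge, this is the only existence result of its kind. More is known for weak solutions. Edelen-Haslhofer-Ivaki-Zhu \cite{EHIZ} described the singularities of mean-convex level set flows in mean-convex domains, and Bao-Haslhofer \cite{BaoH1,BaoH2} treated weak flows through cylindrical singularities, first in convex and then in general domains.\\

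There are two obstacles to surgery in general domains. First, the noncollapsing estimate of Andrews \cite{A} has not been available for surfaces with free boundary, as discussed in \cite{EHIZ,H}. Second, the surface can hit the barrier tangentially while its curvature stays bounded \cite{Ed2,EHIZ}, and no surgery on necks prevents this. In this paper we overcome both. Throughout, $D$ is a compact Riemannian three-manifold with nonempty smooth boundary, and $H_{\partial D}$ is the mean curvature of $\partial D$, which is positive for a Euclidean ball. We make no assumption on the curvature of $D$ or of $\partial D$.

\begin{theorem}[free boundary flow with surgery]\label{thm_main}
Let $K_0\subset D$ be a smooth compact strictly mean-convex free boundary domain.
\begin{enumerate}[(i)]
\item For every $T<\infty$ there is a free boundary flow with surgery on $[0,T]$ starting at $K_0$. It involves finitely many neck surgeries, half neck surgeries and punctures. As the surgery scales tend to zero, these flows converge to the free boundary level set flow.
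\item If $H_{\partial D}\geq 0$, then there are no punctures. Conversely, if $H_{\partial D}<0$ somewhere, then for some $K_0$ punctures cannot be avoided.
\item If $H_{\partial D}>0$, then one choice of surgery parameters works on $[0,\infty)$, and there are only finitely many surgeries. The flow either vanishes in finite time, or converges smoothly with one or two sheets to finitely many stable minimal surfaces with empty or free boundary.
\end{enumerate}
\end{theorem}

Here, a flow with surgery is a $(\delta,w,\HH)$-flow as in Definition \ref{def_flow}. As in \cite{HK2,H}, the parameter $\delta$ measures the quality of the necks, and $\HH=(\Hth,\Hn,\Htr)$ determines when and where they are cut. The parameter $w$ is new. When the domain contains a long flat layer of thickness at most $w$ along $\partial D$, we remove a disk from the layer and round off the edge. We call this a \emph{puncture}. Part (iii) extends the main theorem of \cite{H} from strictly convex to strictly mean-convex barriers.\\

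The proof rests on an a priori estimate and yields canonical neighborhoods. In the next two statements we reflect the domains across $\partial D$.

\begin{theorem}[noncollapsing]\label{thm_nc_intro}
There is an $\alpha=\alpha(D,K_0,T)>0$ such that, for sufficiently good surgery parameters, every point of the surface at a time $t\leq T$ admits interior and exterior balls of radius $\alpha/(H+w^{-1})$.
\end{theorem}

\begin{theorem}[canonical neighborhoods]\label{thm_can_intro}
For sufficiently good surgery parameters, regions of sufficiently high curvature at times $t\leq T$ are, after rescaling, as close as we like to a shrinking sphere, a shrinking cylinder, a bowl, an ancient oval, or the evolution of a standard cap preceded by a shrinking cylinder.
\end{theorem}

\begin{remark}
Restarting at integer times with new parameters, we obtain in every $D$ a flow on $[0,\infty)$ with finitely many surgeries in each bounded time interval. We do not determine its behavior as $t\to\infty$ unless $H_{\partial D}>0$.
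\end{remark}

Let us outline the proof. Andrews compares the surface with tangent balls of radius $\alpha/H$. We flatten these balls slightly at the point opposite to the point of tangency. This allows us to use the radius $1/(\Lambda H+Q)$, where $Q$ is large, and thus to study a first failure of the estimate by blowing up. The limit is Euclidean, and a two-point computation shows that it contains two static parallel planes. Because of the flattening, near such a configuration the estimate only involves the distance between two sheets, and its lower order terms can be controlled directly. This rules out all configurations except sheets parallel to the barrier. A catenoid-like barrier shows that such a sheet bounds a layer along $\partial D$, and these layers are removed by the punctures.

Once noncollapsing is available, we follow Haslhofer-Kleiner \cite{HK1,HK2}. The half-space argument, the treatment of surgeries in the monotonicity formula, and the proofs of convexity and canonical neighborhoods are adapted from their work, which builds on White's \cite{W1,W2}. Weights and reflections at the barrier come from Edelen \cite{Ed1,Ed2}. The surgeries use Hamilton's bending, as in \cite{HS}. Convergence of flows with surgery to the level set flow goes back to Head and Lauer, see \cite{L}, and the long-time argument follows \cite{BH2,H}.

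\section{Definitions and basic properties}

We extend $D$ to a larger Riemannian manifold $(N,g)$, and denote by $s$ the signed distance from $\partial D$, positive in $D$. On a collar $\{|s|<s_0\}$ we use Fermi coordinates $x=(x',s)$ and the reflection $x^*=(x',-s)$. Note that $H_{\partial D}=-\Delta_N s$ on $\partial D$. By \emph{standard coordinates} at $p$ we mean normal coordinates if $p\notin\partial D$, and Fermi coordinates built from normal coordinates of $\partial D$ if $p\in\partial D$.

For a domain $K\subset D$ we write $M$ for its boundary relative to $D$. Free boundary means that $M$ meets $\partial D$ only along $\partial M$, and orthogonally. We denote by $\nu$, $A$, $H$ and $\lambda_1$ the outward normal, second fundamental form, mean curvature and smallest principal curvature. The \emph{doubles} $\hat K$ and $\hat M$ are obtained by adding the mirror image of the part in the collar. The surface $\hat M$ is $C^2$, and under the flow its reflected part moves by mean curvature for the reflected metric $g^*$. The smooth flow exists for a short time, is $C^{2,\alpha}$ up to the initial time, and continues as long as its curvature is bounded \cite{St}. We write $P((x,t),\varrho)=B(x,\varrho)\times(t-\varrho^2,t]$.

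\subsection{The two-point function}
Set $\sigma=10^{-3}$. Fix a smooth concave function $\chi$ on $[0,1]$ such that $\chi(u)=u$ for $u\leq 1-3\sigma$, $\chi$ is constant for $u\geq 1-\sigma$, and $|\chi''|\leq 1/\sigma$. For $x\in M$ and nearby $y\in\hat M\setminus\{x\}$ we define
\begin{equation}
k(x,y)=\frac{\chi(|u|)}{\ell},\qquad \ell=d_N(x,y),\qquad u=-\frac{\langle\nu(x),\exp_x^{-1}y\rangle}{\ell}.
\end{equation}
Only nearby pairs will matter, since $k\leq 1/\ell$. As $x,y\to x_0$, we have $\limsup k\leq |A|(x_0)/2$. For large $\kappa$, the inequality $k(x,\cdot)\leq\kappa$ says that $\hat M$ avoids the interior and exterior \emph{test regions} $\{\ell<\chi(|u|)/\kappa,\ \pm u>0\}$. These regions are smooth, contain balls of radius $1/(5\kappa)$ tangent at $x$, and are unions of balls of radius $c/\kappa$.

Mirror pairs play a special role. At points of $M$ with $0<s<s_0$ and $\langle\nu,\nabla s\rangle>0$ we set
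\begin{equation}
F(x)=2k(x,x^*)=\frac{\chi(\langle\nu,\nabla s\rangle)}{s},
\end{equation}
and elsewhere we set $F=0$.

\subsection{Surgeries}

\begin{definition}[strong necks and layers]
A flow has a \emph{strong $\delta$-neck}, \emph{strong half $\delta$-neck}, or \emph{strong $\delta$-layer} with center $p$ and scale $h$ at time $t$, if in standard coordinates at $p$, after parabolic rescaling by $1/h$ around $(p,t)$, it is smooth in $B_{1/\delta}\times(-1,0]$ and $\delta$-close in $C^{\lfloor1/\delta\rfloor}$ to, respectively:
\begin{itemize}
\item a shrinking solid cylinder of final radius $1$, where $B(p,h/\delta)\cap\partial D=\emptyset$;
\item half of such a cylinder, with axis in $\{s=0\}$, where $p\in\partial D$;
\item the static layer $\{0\leq s\leq 1\}$, where $p\in\partial D$.
\end{itemize}
\end{definition}

Fix a small $z_0>0$, and let $\phi(\zeta)=e^{-1/\zeta}$. Choose a profile $\theta:(-\infty,1]\to[0,1]$ with $\theta=1$ for $\zeta\leq0$, $\theta=1-\phi$ on $(0,z_0]$, and $\theta''<0$ on $(0,1)$, such that the curve $\{|\varrho|=\theta(\zeta)\}$ closes up smoothly with positive curvature at $\zeta=1$. The corresponding solid of revolution is the \emph{standard cap}. Fix also a cutoff function $\beta$ with $\beta=1$ for $\zeta\leq z_0/2$ and $\beta=0$ for $\zeta\geq z_0$, and a large constant $\Gamma$.

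\begin{definition}[surgeries]
In the rescaled coordinates, write the final time slice of a strong neck, half neck or layer as $K^-=\{\varrho\leq f\}$. For necks and half necks, $\varrho$ is the distance from the $z$-axis and $\zeta=\Gamma+1-|z|$. For layers, $\varrho=s$ and $\zeta=\Gamma+1-|x'|$. The surgery replaces this part of $K^-$ by
\begin{equation}
K^\sharp=\{\zeta\leq1,\ \varrho\leq\theta(\zeta)+\beta(\zeta)(f-1)\}.
\end{equation}
For layers, we call it a \emph{puncture}. For necks and half necks, we call it a \emph{neck surgery}, and we call $K^-\cap\{z=0\}\cap B_{1/\delta}$ the \emph{central disk}.
\end{definition}

\begin{lemma}[properties of surgeries]\label{lem_surgery}
For suitable $z_0$ and $\Gamma$ there is a constant $C_0\geq1$ such that, if $\delta$ and $h$ are small enough, then $K^\sharp\subset K^-$ is a smooth free boundary domain, and in rescaled units the following holds.
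\begin{enumerate}[(a)]
\item In the \emph{transition region} $\{0<\zeta\leq z_0/2\}$ points are moved by $\phi$, and we have $|A^\sharp-A|\leq C_0\phi''$ and $H^\sharp-H\geq\phi''/2\geq\phi$. In the region $\{\zeta\geq z_0/2\}$ we have $H^\sharp\geq1/C_0$.
\item On $M^\sharp\cap B_{1/2\delta}$ we have $|A|+|\nabla A|\leq C_0$ and $k\leq C_0$. For neck surgeries we also have $H\geq1/C_0$ there.
\item For neck surgeries, at every new point with $\lambda_1^\sharp<0$ the ratio $\lambda_1/H$ has not decreased. Moreover, the area in $B_{5\Gamma}$ drops by a definite factor.
\end{enumerate}
\end{lemma}

\begin{proof}
For half necks, the free boundary condition says that the angular derivative of $f$ vanishes at $s=0$, and this is preserved. The edge of a puncture is exactly vertical at $s=0$. The inclusion holds because $1-\theta$ is bounded below where $\beta<1$.

In the transition region, $f$ is replaced by $f-\phi$, and $\phi+\phi'\leq4z_0^2\phi''$. The second fundamental form of a graph depends smoothly on its $2$-jet. Hence, in suitable orthonormal frames,
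\begin{equation}
A^\sharp=A+\phi''\big(d\zeta\otimes d\zeta+O(z_0^2+\delta+h)\big).
\end{equation}
This gives the first part of (a). On a neck, $\lambda_1$ is a simple eigenvalue whose eigenvector is close to $\nabla\zeta$. So $\lambda_1$ and $H$ both increase, which gives the first part of (c) in the transition region.

In the region $\{\zeta\geq z_0/2\}$, the surface is close to the rotationally symmetric model. The curvature of the profile is at least $c(z_0)>0$ there. The other principal curvature is positive for caps, and at least $-1/\Gamma$ for punctures. The remaining assertions follow for large $\Gamma$.
\end{proof}

\begin{definition}[free boundary flow with surgery]\label{def_flow}
Let $\delta,w>0$ and $w^{-2}\leq\Hth\leq\Hn\leq\Htr$, and set $r=1/\Hn$. A \emph{$(\delta,w,\HH)$-flow} is a finite concatenation of smooth strictly mean-convex free boundary flows with $H\leq\Htr$, joined by the following operations.
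\begin{enumerate}[(a)]
\item At each time $t\in w^2\mathbb{N}$, strong $\delta$-layers of scale at most $w$ are punctured, one after another, until none is left.
\item Whenever $\max H=\Htr$, we perform neck surgeries (after step (a), if both apply). We use a minimal collection of strong $\delta$-necks and half $\delta$-necks of scale $r$, with disjoint balls $B(p,r/\delta)$, whose central disks separate $\{H=\Htr\}$ from $\{H\leq\Hth\}$ in $K_t^-$. We then discard the components on which $H>\Hth$ everywhere.
\end{enumerate}
If rule (a) is omitted, we speak of a \emph{$(\delta,\HH)$-flow}.
\end{definition}

The $(\delta,\HH)$-flows are the flows considered in \cite{H}, with an explicit choice of caps and with the discarding threshold of \cite{HK2}. We write $\HH^j\to\infty$ if $\Hth^j$, $\Hn^j/\Hth^j$ and $\Htr^j/\Hn^j$ all tend to infinity.

The domains $K_t$ are nested. The centers of any two neck surgeries, and their mirror images, are at distance at least $r/(10\delta)$ from each other. Indeed, after a neck surgery the domain lies locally in a tube with a gap, and a later neck with a closer center would pass through the gap.

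\subsection{The basic inequalities}
From now on we fix $K_0$ and $T$, and only consider times $t\leq T$ unless stated otherwise. Let $\tilde s\leq0$ be a smooth function on $D$ that differs from $s$ by a constant near $\partial D$. We use the weight
\begin{equation}
\varphi=\exp(-at+b\tilde s)\leq1,
\end{equation}
where first $b$ and then $a$ are chosen large, depending only on $D$.

\begin{proposition}[curvature ratio]\label{prop_ratio}
There is a $\Lambda_0=\Lambda_0(D,K_0,T)$ such that, if $\delta$ and $w$ are small enough, every $(\delta,w,\HH)$-flow starting at $K_0$ satisfies $1+|A|\leq\Lambda_0H$.
\end{proposition}

\begin{proof}
We use the following result of Edelen \cite[proof of Theorem 7.1]{Ed1}, which as remarked there also holds in Riemannian manifolds. There are a smooth ambient tensor $S$ and constants $c_1,c_2>0$, depending only on $D$, such that with $\bar A=A+S(\cdot,\cdot,\nu)+c_1g$ the pair of inequalities
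\begin{equation}\label{eq_edelen}
H\geq m\varphi,\qquad(|\bar A|+c_2)\varphi\leq LH
\end{equation}
is preserved by the smooth flow, for every $m>0$ and $L\geq L_0(D,m)$.

Choose $m\leq1$ and $L$ such that \eqref{eq_edelen} holds initially, and consider a surgery of scale $h$. By Lemma \ref{lem_surgery}, in the transition region $H$ increases by at least $\phi''/2h$, while $\varphi$ increases by at most $Ch\phi$ and $(|\bar A|+c_2)\varphi$ by at most $C\phi''/h$. At the other new points, $H\geq1/(C_0h)$ and $|\bar A|+c_2\leq C/h$. So \eqref{eq_edelen} is preserved if $L$ is large and $h$ is small.
\end{proof}

\begin{convention}
We fix $\Lambda\geq\Lambda_0/\eps$, where $\eps=\eps(D)>0$ is a small constant determined in Section \ref{sec_nc}, and we assume that $\Lambda$ is large compared to $C_0$. We set $Q=6C_0/w$. We assume $\delta\leq\bar\delta$ and $w\leq\bar w$, where $\bar\delta$ and $\bar w$ depend on $D,K_0,T$ and may be decreased finitely many times.
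\end{convention}

We call a flow \emph{controlled} as long as it satisfies
\begin{align}
k(x,y)&\leq\Phi(x):=(\Lambda H(x)+Q)/\varphi(x),\label{N1}\\
F&\leq\Lambda H+2/w.\label{N2}
\end{align}
For small $\bar w$, there is a fixed initial time interval on which there are no surgeries, the geometry is bounded, and both inequalities are strict.

\begin{lemma}[control under surgeries]\label{lem_control}
In a controlled flow, every strong $\delta$-layer has scale at least $w/3$. If \eqref{N1} and \eqref{N2} hold strictly before a surgery with center $p$ and scale $h$, then they hold strictly after it. Moreover, after the surgery $k\leq\Phi/2$ for $x\in B(p,h/2\delta)$.
\end{lemma}

\begin{proof}
On a layer of scale $h$ we have
\begin{equation}\label{eq_layer}
F-\Lambda H\geq0.9/h-C\Lambda(\delta/h+1)\geq0.8/h,
\end{equation}
which gives the first assertion. Now let $x\in B(p,h/2\delta)$. By Lemma \ref{lem_surgery}(b), we have $k\leq C_0^2H\leq\Lambda H/4$ after a neck surgery, and $k\leq C_0/h\leq Q/2$ after a puncture.

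For other points $x$, only new points $y$ matter. For a puncture, $k(x,y)\leq1/\ell\leq C\delta/h\leq Q/2$. For a neck surgery, $y$ lies in $\hat K^-$, and so not in the closed exterior test region. If $y$ were in the closed interior test region, then the neck would contain a ball of radius $c/\Phi(x)$. This would force $1/\Phi(x)\leq Ch$, and hence $x\in B(p,Ch)$, which is not the case. This proves \eqref{N1}.

After a neck surgery, the new points satisfy $F\leq\Lambda H/2$. In the transition region of a puncture we have $F=\chi(1)/s$, which increases by at most $C\phi/h$, while $H$ increases by at least $\phi/h$. At the other new points, $F\leq2C_0/h<\Lambda H$. This proves \eqref{N2}.
\end{proof}

\section{Local curvature estimate and static limits}

In this section we study controlled flows. Let $\K^j$ be controlled up to times $t_j\leq T$, which we may assume to be bounded away from zero. Let $x_j\in D$, and let $\mu_j\to\infty$ be such that $Q_j/\mu_j$ is bounded. We freely pass to subsequences. If $\mu_j\,d(x_j,\partial D)\to\infty$, we use standard coordinates at $x_j$. Otherwise we use standard coordinates at the nearest point of $\partial D$, and say that the sequence has a \emph{mirror} $\{s=0\}$. Moving $(x_j,t_j)$ to the origin and parabolically rescaling the doubled flows by $\mu_j$, we obtain a \emph{blowup sequence}.

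All quantities, including $Q_j$ and the surgery scales, now refer to the rescaled flows. The metrics $g$ and $g^*$ converge smoothly to the Euclidean metric, and $|A|\leq\Lambda_0H$. By \eqref{N1} there is an $\alpha>0$ such that, for every $R$ and all large $j$,
\begin{equation}\label{eq_balls}
\begin{gathered}
\text{each point of $\hat M^j_t\cap B_R$ has interior and exterior}\\
\text{Euclidean balls of radius $\min\{R,\alpha/(H+Q_j)\}$.}
\end{gathered}
\end{equation}

\begin{proposition}[flatness]\label{prop_flat}
Consider a blowup sequence with $Q_j\to0$.
\begin{enumerate}[(a)]
\item If $H(Y_j)\to0$ for some bounded sequence of space-time points $Y_j$ on the surfaces, then $|A|\to0$ locally uniformly on $\{t\leq0\}$.
\item If $|A|+|\nabla A|\to0$ locally uniformly at bounded times $\tau_j\leq0$, then $|A|\to0$ locally uniformly on $\{\tau_j\leq t\leq0\}$.
\end{enumerate}
\end{proposition}

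\begin{proof}
Call a surgery \emph{large} if its scale tends to infinity. All punctures are large, by Lemma \ref{lem_control}. Suppose a large surgery modifies a bounded region at a bounded time. Before it, the flow is a strong neck or layer, so $|A|\to0$. Right after it, the hypothesis of (b) holds. No other large surgery can follow in a bounded region, since strong necks and layers are smooth. So we may assume that there are no large surgeries in bounded regions.

\emph{Step 1: area bounds.} For bounded $\varrho$, balls $B$ of radius $\varrho$ in a bounded region, and time intervals $I$ of length at most $\varrho^2$, we claim that
\begin{equation}\label{eq_area}
\int_I|\hat M_t\cap B|\,dt\leq C\varrho^4.
\end{equation}
Since the domains are nested, $\int_I\int_{\hat M_t\cap B}H$ is at most the volume swept out in $B$. This takes care of the points with $H>1/\varrho$. At the other points, by \eqref{eq_balls}, the normal segments of length $c\varrho$ are disjoint. Comparing volumes, these points have area at most $C\varrho^2$ at each time.

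\emph{Step 2: monotonicity.} We equip the double with the metric that equals $g$ for $s\geq0$ and $g^*$ for $s\leq0$. Its Lipschitz constant $\eps_j$ tends to zero. Given a bounded sequence of centers $(p,t^*)$, we adjust the coordinates linearly so that the metric is Euclidean at $p$, and set
\begin{equation}
W=\frac{\psi^2}{4\pi\tau}e^{-|x-p|^2/4\tau},\qquad\tau=t^*-t.
\end{equation}
Here $\psi$ is a cutoff function that equals $1$ on $B(p,R)$ and vanishes outside $B(p,2R)$. We call $\int_{\hat M_t}W$ the \emph{Gaussian area}. In the first variation formula, the boundary terms of the two halves of $\hat M_t$ cancel. So between surgeries
\begin{equation}
\frac{d}{dt}\int W\leq\int\Big(\partial_tW+\mathrm{tr}_{\hat M}\nabla^2W+\frac{(\partial_\nu W)^2}{W}\Big).
\end{equation}
For the Euclidean metric and $\psi=1$, the integrand vanishes. In our case it is bounded by $C\eps_j(|x-p|+\sqrt\tau)^{-3}$, plus a cutoff term of size $C\tau^{-2}e^{-R^2/4\tau}$. By \eqref{eq_area} and a dyadic decomposition, its space-time integral tends to zero if we let $R\to\infty$ slowly with $j$.

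Discarding components decreases the Gaussian area. Consider a neck surgery with center $p_i$, where $|p_i-p|\geq r/(10\delta)$. On $B(p_i,5\Gamma r)$, the function $\sqrt W$ has Lipschitz constant $L_i\leq C|p_i-p|^{-2}$. Let $m_i$ be its minimum on this ball. Since the area drops by a factor $\omega<1$, the Gaussian area increases by at most
\begin{equation}
Cr^2\big(\omega(m_i+CrL_i)^2-m_i^2\big)_+\leq Cr^4|p_i-p|^{-4}.
\end{equation}
The points $p_i\in\R^3$ are $r/(10\delta)$-separated, so these errors add up to at most $C\delta^4$.

\emph{Step 3: initial bounds.} In case (b), by \eqref{eq_balls} the surfaces at time $\tau_j$ converge to a single plane or to the empty set. So their Gaussian areas at all bounded scales are at most $1+o(1)$.

In case (a), shift time and rotate so that $Y_j\to(0,0)$ and $\nu(Y_j)\to e_3$. By \eqref{eq_balls} and nestedness, for $t\leq0$ the domains $\hat K_t$ contain any given compact subset of $\{x_3<0\}$. Fix a large $R$, and let $d(t)$ be the distance from $-Re_3$ to $\hat M_t$. Surgeries of bounded scale do not affect balls of radius $R$, so $d$ is continuous. At a nearest point $y$ we have $H\leq2/R+o(1)$. Hence $d(t)\leq R+2|t|/R+o(1)$. Since $y_3\geq-o(1)$, the point $y$ stays in a set that is bounded independently of $R$, and it admits an exterior ball of radius $\alpha R/3$. Letting $R\to\infty$, we see that $\hat K_t$ converges to $\{x_3\leq0\}$ for every $t\leq0$.

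In particular, the volume swept out tends to zero locally. So every time interval in $(-\infty,0]$ contains times at which $\int H\to0$ locally. At these times, the area of $\{H>1\}$ tends to zero locally. By \eqref{eq_balls}, the points with $H\leq1$ have almost vertical normal and project injectively to $\{x_3=0\}$. Thus, at these times the Gaussian areas with bounded $\tau\geq1$ are at most $1+o(1)$.

\emph{Step 4: conclusion.} Suppose there is a neck surgery in a bounded region, after time $\tau_j$ in case (b). Just before it, the Gaussian area centered at the neck with $\tau=r^2/2$ is close to $\sqrt{2\pi/e}>3/2$. By Steps 2 and 3 it is at most $1+C\delta^4+o(1)$, a contradiction. So there are no such surgeries, and all Gaussian areas are at most $1+o(1)$.

If $|A|$ does not tend to zero, then point-picking as in \cite{W2} gives a limit flow with bounded curvature and $A\neq0$ at the base point. The convergence is in $C^2$ by the Schauder estimates for the Neumann problem. In case (b) these hold up to time $\tau_j$, since the initial surfaces are bounded in $C^3$ and orthogonal to $\partial D$. All Gaussian areas of the limit are at most one, so it is flat by the equality case of Huisken's monotonicity formula. This is a contradiction.
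\end{proof}

\begin{corollary}[local curvature estimate]\label{cor_lce}
There is a $\rho=\rho(D,K_0,T)>0$ such that the following holds for controlled flows and $\varrho\leq1/Q$.
\begin{enumerate}[(a)]
\item If $H(X)\leq1/\varrho$, then $|A|\leq1/(\rho\varrho)$ in $P(X,\rho\varrho)$.
\item If $\varrho|A|+\varrho^2|\nabla A|\leq1$ in $B(x,\varrho)$ at time $t$, then $|A|\leq1/(\rho\varrho)$ in $B(x,\rho\varrho)\times[t,t+\rho^2\varrho^2]$, as long as the flow is controlled.
\end{enumerate}
\end{corollary}

\begin{proof}
Otherwise, take counterexamples with $\rho_j\to0$, rescale by $1/(\rho_j\varrho_j)$, and apply Proposition \ref{prop_flat} (flatness).
\end{proof}

In a blowup sequence, we call a convergent sequence of points $Y_j$, and its limit, \emph{regular} if $H(Y_j)$ is bounded. By part (a) and \eqref{eq_balls}, near a regular point the surfaces consist of one sheet with bounded curvature, and all nearby surgeries have scale bounded below. There are then two possibilities.
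\begin{itemize}
\item A backward parabolic ball of fixed size is unmodified by surgeries. In it, the flows converge smoothly to a Euclidean mean curvature flow.
\item The parabolic distance from $Y_j$ to the points modified by an earlier surgery tends to zero. In this case we call $Y_j$ \emph{fresh}. Let $p$ and $h$ be the center and scale of this surgery. By part (b) and the Schauder estimates, in $B(p,h/20\delta)$ the surfaces at the time of $Y_j$ have the same $C^2$-limit as the postsurgery surfaces, up to discarded components.
\end{itemize}

We now turn to blowups at the scale $w$.

\begin{lemma}[static planes]\label{lem_plane}
Suppose $Q_j\to q\in(0,\infty)$ and $H(0,0)\to0$. Let $P$ be the limit of the tangent planes at the origin. Then, in a collar of $P$ of fixed width, the surfaces converge to the static plane $P$, smoothly on compact subsets of $\{t<0\}$.
\end{lemma}

\begin{proof}
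By Corollary \ref{cor_lce} (local curvature estimate), the curvature is bounded in a backward parabolic ball whose size only depends on $q$ and $\rho$. The scales of the surgeries meeting it are bounded above and below. Their number is bounded, since each removes a definite volume.

By the strong maximum principle, the limit satisfies $H=0$, and hence $A=0$, back to the last surgery time. By Lemma \ref{lem_surgery}, a point of a postsurgery limit with $H=0$ has not been moved, and satisfies $H=0$ in the presurgery limit as well. So we can continue through the surgery times, and the limit is a static flat disk. We now repeat this argument at the points of the disk, and obtain the whole plane for all $t<0$. The collar is provided by \eqref{eq_balls}.
\end{proof}

\begin{lemma}[filling]\label{lem_fill}
Suppose $Q_j\to q\in(0,\infty)$ and the sequence has a mirror. Let $t\leq0$ and $0<h_1<h_2$. If every compact subset of $\{h_1<s<h_2\}$ lies in $K^j_t$ for large $j$, then so does every compact subset of $\{0\leq s<h_2\}$.
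\end{lemma}

\begin{proof}
For $h\in(h_1,h_2)$ and large $R$, consider
\begin{equation}
Z=\{0\leq s\leq h,\ |x'|\leq R+s^2\}.
\end{equation}
Its lateral boundary meets the mirror orthogonally, and has negative mean curvature if $2R>1+4h^2$. A fixed neighborhood of its top lies in $K^j_t$, and hence in all earlier slices. For large $j$, we show that $Z$ lies in the interior of all slices, from the initial one up to time $t$.

The rescalings of $\hat K_0$ converge to a half-space perpendicular to the mirror, to the empty set, or to $\R^3$. Since they contain $K_t^j$, the limit is $\R^3$. So the claim holds initially. Along the smooth flow, a first contact would occur on the lateral boundary, which contradicts $H>0$. Discarding does not affect $Z$, since $Z$ is connected and meets $K_t^j$.

Since $r\leq w^2$ before rescaling, the neck scales tend to zero. Each point of $Z$ lies in a ball of fixed radius in the doubled domain, so neck surgeries do not affect $Z$. Finally, suppose a puncture affects a point of $Z$. The vertical segment from this point to the top of $Z$ lies in $Z\subset K^-$, and thus in the layer. So the puncture also affects its upper endpoint. This is impossible, since that endpoint is in the interior of $K_t^j$.
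\end{proof}

\begin{proposition}[layers]\label{prop_layer}
In the setting of Lemma \ref{lem_plane}, suppose that the sequence has a mirror and $P=\{s=h\}$ with $h>0$. Then $K_t^j$ converges to $\{0\leq s\leq h\}$, smoothly on compact subsets of $\{t<0\}$.
\end{proposition}

\begin{proof}
If the domains were above $P$, then by Lemma \ref{lem_fill} (filling) they would also be below $P$, which is absurd. So they are below $P$, and by the same lemma they fill the whole layer.

Suppose that at some time $t<0$ there are also points of $K_t^j$ above the collar of $P$, at bounded distance. Fix a point $z$ in the upper half of the collar, and let $d_j(t')$ be its distance from the part of $K^j_{t'}$ above the collar. Let $T_j\to\infty$ slowly. On $[-T_j,t]$, the function $d_j$ is bounded and nondecreasing. Almost everywhere, its derivative is comparable to the value of $H$ at a nearest point. So there are times at which $H\to0$ at such a point.

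We recenter the sequence at these points, and apply Lemma \ref{lem_plane} (static planes). This gives a second static plane. It is disjoint from $P$, and hence parallel to it, and the domains lie above it. This contradicts the first sentence of the proof.
\end{proof}

\section{Noncollapsing}\label{sec_nc}

The goal of this section is the following result, which implies Theorem \ref{thm_nc_intro}.

\begin{theorem}[noncollapsing]\label{thm_nc}
If $\delta\leq\bar\delta$ and $w\leq\bar w(\delta)$, then every $(\delta,w,\HH)$-flow starting at $K_0$ is controlled for $t\leq T$. If $H_{\partial D}\geq0$, then there are no punctures.
\end{theorem}

If the first assertion fails, there is a first time at which equality holds in \eqref{N1} or \eqref{N2}. By Lemma \ref{lem_control} (control under surgeries), it is reached along a smooth part of the flow. The flow is controlled up to this time. We rule out the two cases in turn.

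\subsection{Mirror pairs}
Let $q(t)$ be a large function of time, and suppose $F$ touches $\Lambda H+q$ from below for the first time. This cannot happen near $\partial M$, where $F\leq C(1+|A|)\leq C\eps\Lambda H$, nor at $s=s_0$. Write $u=\langle\nu,\nabla s\rangle$ and $v^2=1-u^2=|\nabla^Ms|^2$. We have
\begin{equation}
\begin{gathered}
\heat s=-\mathrm{tr}_M\nabla^2s=H_{\partial D}(x')+O(s+v^2),\\
|\nabla u|\leq C(1+|A|),\qquad|\heat u|\leq C(1+|A|)^2,
\end{gathered}
\end{equation}
where $C=C(D)$. Moreover,
\begin{multline}
\heat F=\frac{\chi'}{s}\heat u-\frac{\chi''}{s}|\nabla u|^2+\frac{2\chi'}{s^2}\langle\nabla u,\nabla s\rangle\\
-\frac{\chi}{s^2}\heat s-\frac{2\chi v^2}{s^3}.
\end{multline}
At the touching point, $1+|A|\leq\eps\Lambda H\leq\eps\chi/s$. In particular, $s\leq\eps$. The first three terms vanish unless $v^2\geq\sigma$, so they are bounded by $C\eps\chi v^2/s^3$. The same bound holds for the contribution of $O(v^2)$ to the fourth term. We also have $\heat H\geq H^3/2-CH$. For small $\eps$, the maximum principle thus gives
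\begin{equation}\label{eq_mirror}
\frac{\Lambda H^3}{2}+q'+\frac{v^2F}{s^2}\leq CF-H_{\partial D}(x')\frac{F}{s}.
\end{equation}

Suppose first that $H_{\partial D}\geq0$. Since $F=\Lambda H+q$, we get $q'\leq Cq+C\Lambda$. This is false for $q=C_1e^{C_1t}$ with $C_1=C_1(D,K_0,\Lambda)$ large. Hence the inequality $F<\Lambda H+C_1e^{C_1t}$ is preserved by the smooth flow, and by neck surgeries as in Lemma \ref{lem_control}. By \eqref{eq_layer}, for small $w$ there is no strong $\delta$-layer of scale at most $w$. This proves the second assertion of Theorem \ref{thm_nc}.

Now let $D$ be arbitrary, fix $\delta$, and suppose that the first equality occurs in \eqref{N2} for a sequence of flows with $w_j\to0$. We apply \eqref{eq_mirror} with $q=2/w_j$. Since $s\leq1/F\to0$, we first get $v^2\leq Cs\to0$, and then $H^3\leq CF^2$. Hence
\begin{equation}
w_jH\to0,\qquad w_jF\to2,\qquad s/w_j\to\chi(1)/2.
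\end{equation}
We rescale by $1/w_j$. By Proposition \ref{prop_layer} (layers), for $t<0$ the flows converge smoothly to a static layer of thickness $\chi(1)/2<1$. So for large $j$, at some time in $w_j^2\mathbb N$ a strong $\delta$-layer of scale less than $w_j$ has not been punctured. This contradicts Definition \ref{def_flow}(a).

\subsection{The Euclidean two-point computation}

\begin{lemma}[two-point maximum principle]\label{lem_two}
There is an $\eps>0$ with the following property. Consider a mean curvature flow in $\R^3$ that is smooth in backward parabolic neighborhoods of two points $x\neq y$ at time $0$. Suppose that $H\geq0$ and $k\leq\Lambda'H+q'$ for nearby pairs, where $\Lambda'>0$ and $q'\geq0$ are constants, with equality at $(x,y)$. If $k(x,y)>0$ and $|A|(x)\leq\eps k(x,y)$, then $H(x)=0$ and $x-y$ is normal to the surface at $x$.
\end{lemma}

\begin{proof}
Set $\xi=x-y$, and scale so that $|\xi|=1$. Replacing $(\nu,A)$ by $(-\nu,-A)$ if necessary, we may assume $u=\langle\xi,\nu\rangle>0$. We write
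\begin{equation}
k=G(\xi,\nu)=\frac{\chi(\langle\xi,\nu\rangle/|\xi|)}{|\xi|}.
\end{equation}
Choose an orthonormal basis $e_1,e_2$ of the tangent plane at $x$ such that $\xi=u\nu+ve_1$ with $v\geq0$. Set $\xi^\perp=-v\nu+ue_1$, so that $e_1=v\xi+u\xi^\perp$. The tangent plane at $y$ is orthogonal to $\nabla_\xi G=-\chi\xi-v\chi'\xi^\perp$. So it has the orthonormal basis
\begin{equation}
e_1'=\frac{-v\chi'\xi+\chi\xi^\perp}{R},\qquad e_2'=e_2,\qquad\text{where }R=\sqrt{\chi^2+v^2\chi'^2}.
\end{equation}
We have $E:=e_1-e_1'=E_1\xi+E_2\xi^\perp$, with $E_1=v(1+\chi'/R)$ and $E_2=u-\chi/R$.

In normal coordinates at $x$ and $y$, consider $\mathcal L=\partial_t-\sum_i(\partial_{e_i}+\partial_{e_i'})^2$. Then $\mathcal L\xi=0$, $\mathcal L\nu=|A|^2\nu$ and $\mathcal LH=|A|^2H$. With $V_i=(e_i-e_i',Ae_i)$, this gives
\begin{equation}\label{eq_L}
0\geq\mathcal L(\Lambda'H+q'-k)=\Lambda'|A|^2H-|A|^2u\chi'+\sum_iD^2G(V_i,V_i).
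\end{equation}
Computing in polar coordinates, we find
\begin{equation}
G_{\xi\xi}(E,E)=2\chi E_1^2+4v\chi'E_1E_2+(v^2\chi''-u\chi'-\chi)E_2^2.
\end{equation}
If $u\leq1-3\sigma$, then $E_1=2v$ and $E_2=0$, so this equals $8uv^2$. Otherwise $v^2\leq6\sigma$, $v^2|\chi''|\leq6$, $v\leq E_1\leq3v$ and $|E_2|\leq3v^2$, so it is at least $2\chi v^2-108v^4\geq v^2$. In both cases,
\begin{equation}
G_{\xi\xi}(E,E)\geq uv^2\qquad\text{and}\qquad|E|\leq Cv.
\end{equation}
Since $\langle E,e_1\rangle=|E|^2/2$, the remaining second derivatives are
\begin{equation}
\begin{aligned}
G_{\xi\nu}(E,Ae_1)&=\Big(\chi''v\,\partial_Eu+\chi'\big(\tfrac12|E|^2-2vE_1\big)\Big)A_{11},\\
G_{\nu\nu}(Ae_i,Ae_i)&=\chi''v^2A_{1i}^2.
\end{aligned}
\end{equation}
Recall that $|A|\leq\eps\chi\leq\eps u$. So these terms are bounded by $C\eps uv^2$. The same holds for $|A|^2u\chi'$, because $\chi'=0$ unless $v^2\geq\sigma$. For small $\eps$, we conclude from \eqref{eq_L} that $0\geq\Lambda'|A|^2H+uv^2/2$. This proves the lemma.
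\end{proof}

\subsection{General pairs}
Suppose that the first equality occurs in \eqref{N1}, at a pair $(x_j,y_j)$, for a sequence of flows with $\delta_j\to0$ and $w_j\to0$. We rescale by $\Phi(x_j)$. Then $k(x_j,y_j)=1$, $\ell_j\leq1$ and $|A|(x_j)\leq\eps$.

\emph{Step 1: smooth convergence near both points.} The points $x_j$ are regular. They are not fresh. Otherwise, since $\delta_j\to0$, the limit surface would agree everywhere with a postsurgery limit, on which $k\leq\Phi/2$ by Lemma \ref{lem_control}. So the flows converge smoothly near $x_j$. Since $k\leq\eps$ near the diagonal, $\ell_j$ is bounded below.

The points $y_j$ are regular as well. If $y_j$ lies on the interior test region, this follows by comparing curvatures. If it lies on the exterior test region, then it moves away from this region with speed $H(y_j)$. Since $|\nabla_yk|\geq1$, we get
\begin{equation}
0\geq\partial_t(\Phi-k)\geq\tfrac12H(y_j)-C.
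\end{equation}
As above, the points $y_j$ are not fresh. So the flows converge smoothly near both points. We denote the limit points by $x$ and $y$.

\emph{Step 2: two parallel planes.} In the limit, $\Phi=\Lambda'H+q'$ with constants $\Lambda'$ and $q'$. If there is a mirror, then the limit is symmetric, so $k\leq\Phi$ also holds at reflected points. By Lemma \ref{lem_two} (two-point maximum principle), $H(x)=0$ and $x-y$ is normal at $x$. In particular, $q'=1$, and $Q_j$ has a positive limit.

By Lemma \ref{lem_plane} (static planes), the limit contains a static plane $P$ through $x$. Since $k\leq1$ along $P$, the sheet through $y$ has distance at least $\chi(1)$ from $P$, with equality at $y$. By the strong maximum principle, this sheet is flat and parallel to $P$.

Suppose there is a mirror. The planes $P$ and $P^*$ cannot cross, and $P$ is not the mirror, because $k(x_j,x_j^*)\leq1$. So $P$ is either perpendicular to the mirror, or parallel to it at positive distance. In the latter case, Proposition \ref{prop_layer} (layers) shows that $y=x^*$ and $F(x_j)\to2$. But \eqref{N2} gives $F(x_j)\leq\Lambda H+Q_j/3\leq1/3+o(1)$. Hence, if there is a mirror, $P$ is perpendicular to it.

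\emph{Step 3: lower order terms.} We return to the unrescaled flows and drop the index $j$. In this step, $C$ only depends on $D$. By Step 2, $|A|=o(1/\ell)$ near $x$ and $y$, and $k=\chi(1)/\ell$ for nearby pairs. Let $d$ be the distance in $N$ from the sheet of $\hat M_t$ through $y$. Near $x$, it is $C^2$ in space and $C^1$ in time, and $y$ is the nearest point to $x$. Thus, the function
\begin{equation}
f=\log d+\log(\Lambda H+Q)-\log\varphi
\end{equation}
on the surface attains at $x$ its minimum over nearby points and earlier times.

Write $\nu_s(y)=\langle\nu(y),\nabla s\rangle$. We claim that if $s(x)=0$ or $s(y)\leq0$, then
\begin{equation}\label{eq_close}
|s(y)|\leq C\ell^2\qquad\text{and}\qquad|\nu_s(y)|\leq C\ell.
\end{equation}
Indeed, in these cases $|s(y)|\leq|s(x)-s(y)|=o(\ell)$. Since the sheet is orthogonal to $\partial D$, we have $|\nu_s(y)|\leq o(1)|s(y)|/\ell$. Along the normal geodesic from $y$ to $x$ we get $|s(x)-s(y)|\leq\ell|\nu_s(y)|+C\ell^2$. Combining these inequalities gives \eqref{eq_close}.

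Suppose $x\in\partial M$, and let $\eta=-\nabla s$ be the outward conormal. By \eqref{eq_close}, $|\eta(\log d)|\leq C$. Moreover, $\eta(H)=A_{\partial D}(\nu,\nu)H$ and $\eta(\log\varphi)=-b$. So $\eta(f)\geq b-C>0$, which is impossible at a minimum.

Hence $x\notin\partial M$. We have
\begin{equation}
\heat d=\partial_td-\Delta_Nd+\nabla^2d(\nu,\nu).
\end{equation}
If $y\in M$, then the flow equation at $y$ and the Riccati inequality give $\partial_td-\Delta_Nd\geq-C\ell$. If $y$ lies on the reflected part, there is an additional error, namely the difference of the mean curvatures for $g$ and $g^*$. Now $g-g^*=O(s)$, and at $s=0$ the only Christoffel symbols that differ are those with exactly one normal index. So the error is at most $C|s(y)|(1+|A|)+C|\nu_s(y)|$, which by \eqref{eq_close} is at most $C\ell$. Finally, since $\nabla^2d(\nabla d,\cdot)=0$, we have
\begin{equation}
|\nabla^2d(\nu,\nu)|\leq|\nabla^2d|\,|\nabla^Md|^2\leq o(1)|\nabla^Md|^2/\ell.
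\end{equation}
It follows that $\heat\log d\geq-C$. We also have $\heat\log(\Lambda H+Q)\geq-C$ and $\heat\log\varphi\leq-a+Cb$. Therefore $\heat f\geq a-C(1+b)>0$, which is impossible at a minimum. This completes the proof of Theorem \ref{thm_nc}.\qed

\section{Canonical neighborhoods}

In this section we fix $\delta$ and $w$ as in Theorem \ref{thm_nc} (noncollapsing), and consider $(\delta,w,\HH^j)$-flows starting at $K_0$ with $\HH^j\to\infty$. All blowup sequences then satisfy $Q_j\to0$.

We use the following consequence of Hamilton's strong maximum principle \cite{Ham}, see \cite[Appendix]{W1}. Consider a smooth Euclidean flow with $H>0$ in a backward parabolic ball. If $\lambda_1/H$ attains a nonpositive minimum at the center, then this minimum is zero, and the surface locally splits off a line in the null direction.

\begin{lemma}[convexity]\label{lem_convex}
For every sequence of points $X_j$ with $t_j\leq T$ and $H(X_j)\to\infty$, we have $\liminf(\lambda_1/H)(X_j)\geq0$.
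\end{lemma}

\begin{proof}
Let $\gamma\geq-\Lambda_0$ be the infimum of this quantity over all such sequences of flows and points. It is attained by a diagonal sequence, which we rescale by $H(X_j)$. Suppose $\gamma<0$. If $X_j$ is fresh, then the surgery is not large, by Proposition \ref{prop_flat}(b). So it is a neck surgery, and by Lemma \ref{lem_surgery}(c) we can replace $X_j$ by points of the presurgery neck. These are not fresh, since the neck is strong. Thus we get a smooth limit on which $\lambda_1/H$ attains a negative minimum, a contradiction.
\end{proof}

Together with $|A|\leq\Lambda_0H$, this shows that $A\geq0$ at all regular points of all blowup limits. We now prove Theorem \ref{thm_can_intro} in the following precise form.

\begin{theorem}[canonical neighborhoods]\label{thm_can}
Let $X_j$ be points with $t_j\leq T$ and $H(X_j)\to\infty$. Then the doubled flows, rescaled by $H(X_j)$ around $X_j$, subconverge for $t\leq0$ to a shrinking sphere, a shrinking cylinder, a bowl, an ancient oval, or the evolution of a standard cap preceded by a shrinking cylinder. The convergence is smooth away from the surgery time. If there is a mirror, then the limit is symmetric.
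\end{theorem}

\begin{proof}
Since $H(0,0)=1$, Proposition \ref{prop_flat} (flatness) shows that no large surgery occurs in a bounded region, and that $H$ is locally bounded below. By \eqref{eq_balls}, all slices $\hat K^j_t$ with $t\leq0$ contain a fixed ball $B$ whose boundary is close to the origin.

\emph{Step 1: time slices.} Let $\tau_j\leq0$ be bounded times, and pass to a Hausdorff limit of the complements of $\hat K^j_{\tau_j}$. Let $\Omega$ be the component containing $B$ of the complement of this limit. By Proposition \ref{prop_flat}(b), $\Omega\neq\R^3$. We claim that $\Omega$ is convex and that all its boundary points are regular.

A boundary point that is touched by an interior ball is regular, so $A\geq0$ there. On the other hand, a nonconvex connected open set always has a boundary point where it is touched from inside by a smooth domain with a negative principal curvature \cite[Section 2.1]{Ho}. Hence $\Omega$ is convex.

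Let $\mathcal C$ be the tangent cone of $\Omega$ at a boundary point $y$. By a diagonal argument, $\mathcal C$ arises in the same way from another blowup sequence, and we can arrange that the neck scale of this sequence tends to zero or to infinity. If $\mathcal C$ is not a half-space, then it has a regular boundary point $y'$ other than the vertex. If $y'$ is fresh, then the surgery is large, so $H(y')=0$. If $y'$ is not fresh and $H(y')>0$, then the surface splits in the radial direction by the strong maximum principle. This is impossible, since $H$ is homogeneous of degree $-1$. So $H(y')=0$ in either case, and $\mathcal C$ is a half-space after all, by Proposition \ref{prop_flat}(a).

It follows that for small $\varrho$ there is a ball of radius $\varrho$ in $\Omega$ that touches $\partial\Omega$ at distance $o(\varrho)$ from $y$. By Corollary \ref{cor_lce} (local curvature estimate), $y$ is regular. This proves the claim.

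\emph{Step 2: the limit flow.} The times $\tau_j$ were arbitrary. So for every $R$, the curvature is uniformly bounded on the component of $\hat K_t^j\cap B_R$ that contains $B$, for $-R^2\leq t\leq0$. These components subconverge to an ancient flow that is smooth apart from neck surgeries. It is convex and noncollapsed, and $H>0$. By Brendle-Choi \cite{BC} and Angenent-Daskalopoulos-Sesum \cite{ADS}, a smooth ancient flow in $\R^3$ with these properties is a sphere, a cylinder, a bowl or an oval.

Suppose the limit contains a neck surgery. The collection in Definition \ref{def_flow}(b) is minimal. So there is a path in $K^-$ from $\{H=\Htr\}$ to $\{H\leq\Hth\}$ that crosses this central disk once and avoids the others. Since $\HH^j\to\infty$, both halves of the path leave every bounded set. Hence the presurgery limit is a convex set with two ends, and contains a line. There is no other surgery on it at the same time, since that would block the path.

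A convex postsurgery slice has a strictly convex point, and so contains no line. By nestedness, there are therefore no earlier or later surgeries. By the classification, the flow before the surgery is a round cylinder. So $f\to1$, and the caps are exactly standard. The half containing the trigger point is discarded, and the other half evolves smoothly from the standard cap.

\emph{Step 3: other components.} All these limits sweep out $\R^3$ as $t\to-\infty$. A point that has been passed by the surface, or removed by the surgery, does not return to the domain. So there are no other components, and the whole doubled flows converge. In particular, the limit inherits their symmetry.
\end{proof}

\section{Existence and long-time behavior}

\begin{proposition}[existence]\label{prop_exist}
Let $\delta\leq\bar\delta$ and $w\leq\bar w(\delta)$. If $\Hth$, $\Hn/\Hth$ and $\Htr/\Hn$ are large enough, then there is a $(\delta,w,\HH)$-flow on $[0,T]$ starting at $K_0$.
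\end{proposition}

\begin{proof}
By Proposition \ref{prop_ratio} (curvature ratio) and Theorem \ref{thm_nc} (noncollapsing), as long as $H\leq\Htr$ the surfaces have bounded curvature, stay embedded, and meet $\partial D$ only along their boundary. So the smooth flow continues until an operation is due.

Punctures can always be performed, and each removes a volume of at least $cw^3$. If a separating collection of necks exists, then we pass to a minimal one and perform step (b) of Definition \ref{def_flow}. This discards all points with $H=\Htr$, and removes a volume of at least $c\Htr^{-3}$. So only finitely many operations occur, and it remains to find a separating collection.

Suppose that none exists, at some time $t_j\leq T$, for a sequence of flows with $\HH^j\to\infty$. Choose a maximal collection of strong $\delta$-necks and half $\delta$-necks of scale $r_j$ with disjoint balls $B(p,r_j/\delta)$. There are paths in the domain from $\{H=\Htr^j\}$ to $\{H\leq\Hth^j\}$ that avoid all their central disks. Let $\gamma_j$ be such a path whose length is within $r_j/j$ of the infimum.

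Let $z_j$ be the last point of $\gamma_j$ that has a nearest point $x_j$ on the surface with $H(x_j)\geq\Hn^j$. It also has a nearest point $\tilde x_j$ with $H(\tilde x_j)\leq\Hn^j$. We apply Theorem \ref{thm_can} (canonical neighborhoods) at $x_j$. The limit contains no half-space, so $z_j$ and $\tilde x_j$ stay at bounded distance. Since $H>0$ on the limit, $H(x_j)$ is comparable to $\Hn^j$. Hence both endpoints of $\gamma_j$ go to infinity.

The central disks that stay at bounded distance converge to flat cross-sections, which cut the limit into convex pieces. The paths $\gamma_j$ converge to a complete length-minimizing curve in one of these pieces, that is, to a line. So the limit flow is a cylinder without surgeries. If there is a mirror, then the line lies on one side of it, so the axis of the cylinder is contained in the mirror.

Since $H$ is constant on the cylinder, $H(x_j)/\Hn^j\to1$. So for large $j$ there is a strong $\delta$-neck or half $\delta$-neck of scale $r_j$ at bounded distance. By maximality, some member of our collection stays at bounded distance. Its central disk is a cross-section of the cylinder, so $\gamma_j$ crosses it. This is a contradiction.
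\end{proof}

Let $L_t$ be the free boundary level set flow of $K_0$, see \cite{GS} and \cite[Section 3]{EHIZ}. We recall its properties. A smooth subsolution is a family of domains that move inwards at least as fast as the mean curvature flow, and whose outward normal satisfies $\langle\nu,\nabla s\rangle\leq0$ on $\partial D$. The level set flow is the maximal family of closed sets that avoids all smooth subsolutions. Level set flows of disjoint sets stay disjoint, and $L_{t+\tau}$ lies in the interior of $L_t$ for $\tau>0$.

\begin{proposition}[convergence to the level set flow]\label{prop_lsf}
Let $\K^j$ be flows with surgery on $[0,T]$ starting at $K_0$, such that $\Hth^j\to\infty$ and the scales of all surgeries tend to zero. Then for every $\tau>0$ and all large $j$ we have $L_{t+\tau}\subset K_t^j\subset L_t$ for all $t\leq T$.
\end{proposition}

\begin{proof}
The second inclusion holds because surgeries only shrink the domains. Let $\{C_t\}$ be a Hausdorff limit of the space-time tracks of $D\setminus K_t^j$. We claim that it avoids all smooth subsolutions.

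Let $S_t=\{\psi(\cdot,t)\geq0\}$, for $t\in[t_1,t_2]$, be a smooth subsolution with $S_{t_1}\cap C_{t_1}=\emptyset$. Choose $b'$ large, then $a'$ large, and then $\eps'$ small. Then $S_t'=\{\psi\geq-\eps'e^{-a't+b'\tilde s}\}$ is a strict subsolution on a slightly larger time interval, and $S'_{t_1}$ lies in the interior of $K_{t_1}^j$ for large $j$. This inclusion is preserved along the smooth flow, by the maximum principle.

It is also preserved by the operations, for large $j$. Indeed, at the scale of a surgery, $S_t'$ looks near each of its points like a set containing a quarter-space, which does not fit into a neck or a layer. Moreover, each component of $S_t'$ contains a ball of fixed radius, which does not fit into a component with $H>\Hth^j$. This proves the claim.

Hence $C_t$ is contained in the level set flow of the closure of $D\setminus K_0$. Since this closure is disjoint from $L_\tau$, we get $C_t\cap L_{t+\tau}=\emptyset$. The first inclusion follows by compactness.
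\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Part (i) follows from Propositions \ref{prop_exist} and \ref{prop_lsf}. The first assertion of (ii) is contained in Theorem \ref{thm_nc}.

For the second assertion of (ii), suppose $H_{\partial D}\leq-c<0$ near $p\in\partial D$. Let $R$ be small and $0\leq h\leq R^3$. In standard coordinates at $p$, consider the graph of $f=h+\frac{c}{16}|x'|^2$ over $\{|x'|\leq2R\}$. With respect to the upward normal, it satisfies
\begin{equation}
H=-H_{\partial D}-\Delta f+O(R)\geq c/2.
\end{equation}
Near $|x'|=R$, at the scale $h_1=cR^2/16$, it is as close to a flat layer as we like. We round it off there as in a puncture, using $\zeta=(|x'|-R)/h_1$. By the computation in Lemma \ref{lem_surgery}(a), for $h>0$ this gives a strictly mean-convex free boundary domain.

As $h\to0$, these surfaces converge smoothly to a surface that is tangent to $\partial D$ at $p$. So their smooth free boundary flows in $N$ exist for a uniform time, with uniformly bounded curvature and with $H\geq c/4$ near $p$. Hence, for small $h>0$ the flow crosses $\partial D$ near $p$ before time $Ch$. For such an initial domain and all large $\Htr$, no neck surgery is triggered before then, and so no $(\delta,\HH)$-flow exists beyond that time.

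Finally, suppose $H_{\partial D}>0$. By \cite[Theorem 1.5]{EHIZ}, either $L_t$ vanishes in finite time, or $\partial L_t$ converges smoothly, with one or two sheets, to a finite union $\Sigma$ of stable minimal surfaces with empty or free boundary. In the first case, we choose $T$ beyond the extinction time and use $K_t\subset L_t$.

In the second case, choose $T$ so large that for $t\geq T-1$ each component of $\partial L_t$ is a graph with small $C^3$-norm over a component of $\Sigma$ or over its double cover. Fix $\delta$ and $w$ for this $T$, and consider the flows from Proposition \ref{prop_exist} with $\HH^j\to\infty$. They have no punctures, so Proposition \ref{prop_lsf} applies. Hence, for $t\in[T-1,T]$ the surfaces $M_t^j$ converge to $\partial L_t$ in the Hausdorff sense. Touching them from inside by balls of a fixed radius, we find points with bounded $H$ that become dense. By Corollary \ref{cor_lce} (local curvature estimate) and \eqref{N1}, the surfaces $M_T^j$ converge smoothly to $\partial L_T$ with multiplicity one.

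Fix a small $\tau>0$ and a large $j$, and continue $K_T^j$ by the smooth flow. By comparison, each sheet stays between the corresponding sheets of $\partial L_t$ and $\partial L_{t+\tau}$. So it is a graph with small $C^0$-norm, which tends to zero as $t\to\infty$. As long as its $C^2$-norm is at most one, the Schauder estimates show that its $C^2$-norm is in fact small. Hence the flow stays smooth and embedded for all $t\geq T$, satisfies $H<\Htr$, and converges smoothly to $\Sigma$. It is thus a $(\delta,\HH)$-flow on $[0,\infty)$ with finitely many surgeries. This proves (iii).
\end{proof}

\end{document}
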